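# GLOBAL SOLUTIONS OF A SUPERCRITICAL SEMILINEAR HEAT EQUATION: DECAY WITHOUT GRADIENT ASSUMPTIONS AND GROW-UP WITHOUT CONVEXITY

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study global classical solutions of $u_t-\Delta u=|u|^{p-1}u$ for $p>(n+2)/(n-2)$. Souplet proved that they are bounded and decay when the domain is convex and the gradient of the initial data decays at infinity. He asked whether convexity is needed for boundedness.

In $\mathbb R^n$ we remove the condition on the gradient and allow the critical rate of spatial decay. It suffices that $u_0\in L^\infty\cap L^{n(p-1)/2}$, or that $\limsup|x|^{2/(p-1)}|u_0|$ be small. More generally, it suffices that a critical Morrey norm of exponent $q>p+1$ be small at large scales, and the number $p+1$ cannot be lowered in general.

We show that bounded starshaped domains behave like convex ones, but that boundedness **fails in general domains**. For every $p\ge p_{JL}$ we construct a smooth bounded domain with a positive global solution whose maximum tends to infinity. For every supercritical $p$ we give a counterexample in an unbounded domain, with compactly supported data.

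**Keywords:** Semilinear heat equation, supercritical power, global solutions, grow-up, Morrey spaces, singular steady states

## 1. Introduction.

This article is concerned with the problem
$$\begin{cases}u_t-\Delta u=f(u):=|u|^{p-1}u,&x\in\Omega,\ t>0,\\ u=0,&x\in\partial\Omega,\ t>0,\\ u(x,0)=u_0(x),&x\in\Omega,\end{cases}\tag{1.1}$$
where $\Omega\subset\mathbb R^n$ is a domain of class $C^{2+\alpha}$ and $u_0\in L^\infty(\Omega)$. We write $T_{max}(u_0)$ for the existence time of the classical solution and $G_t$ for the Gaussian heat kernel. Functions on $\Omega$ are extended by $0$. We always assume
$$n\ge3,\qquad p>p_S=\frac{n+2}{n-2},$$
and we set
$$\beta=\frac1{p-1},\qquad m=2\beta,\qquad q_c=\frac{n(p-1)}2 .$$
The inequality $p>p_S$ is equivalent to $p+1<q_c$, and also to $2m+2<n$.

A classical question is whether a global solution can be unbounded; see [22] for its history. For $p>p_S$ and without symmetry, the following is known. Case (i) is due to Chou, Du and Zheng [6] and to Blatt and Struwe [1]. Cases (ii) and (iii) are due to Souplet [25].

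**Theorem A.** *A global solution of (1.1) satisfies $t^\beta\|u(t)\|_\infty\to0$ as $t\to\infty$ in each of the following cases:*

*(i) $\Omega$ is bounded and convex;*

*(ii) $\Omega=\mathbb R^n$, and either $\nabla u_0\in L^q$ with $2\le q<\frac{n(p-1)}{p+1}$, or $u_0\in BC^1$ and $|\nabla u_0|=o(|x|^{-m-1})$;*

*(iii) $\Omega$ is convex, $u_0\in BC^1$, and $t^{m+1}\|G_t*|\nabla u_0|^2\|_\infty+t^{m}\|G_t*u_0^2\|_\infty\to0$.*

To our knowledge these are still the best nonradial results; compare the account in [23]. The question whether boundedness persists without convexity is posed in [25, Remark 3.2(iv)]. Quittner and Souplet [23] have since shown that, in any smooth bounded domain, a nonnegative global unbounded solution, if there is one, must lie on the threshold of blowup.

We have two goals:

(a) to replace the gradient conditions for the Cauchy problem by a nearly optimal condition on the size of $u_0$;

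(b) to determine whether the convexity assumption can be dropped.

## 2. Main results.

### 2.1. Boundedness and decay of global solutions.

The size of a function at large scales will be measured by the seminorm
$$[\phi]_q=\limsup_{R\to\infty}\ \sup_{a\in\mathbb R^n}R^{m-n/q}\|\phi\|_{L^q(B_R(a))}.$$

**Theorem 1.** *Let $\Omega=\mathbb R^n$ and $p+1<q<q_c$. There exist $\varepsilon_*,C>0$, depending only on $n,p,q$, with the following property. If $u_0\in L^\infty$, $[u_0]_q\le\varepsilon_*$ and $u$ is global, then $u$ is bounded and*
$$\limsup_{t\to\infty}t^\beta\|u(t)\|_\infty\le C[u_0]_q .$$

**Corollary 2.** *Let $\Omega=\mathbb R^n$, $u_0\in L^\infty$, and let $u$ be global.*

*(i) If $u_0\in L^{q_c}$, or if $u_0=o(|x|^{-m})$ as $|x|\to\infty$, then $t^\beta\|u(t)\|_\infty\to0$.*

*(ii) If $\ell:=\limsup_{|x|\to\infty}|x|^m|u_0(x)|$ is below a positive constant depending only on $n,p$, then $\limsup_{t\to\infty} t^\beta\|u(t)\|_\infty\le C(n,p)\ell$.*

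**Theorem 3.** *If $\Omega$ is bounded and starshaped, then every global solution of (1.1) satisfies $\|u(t)\|_\infty\to0$ as $t\to\infty$.*

### 2.2. Global unbounded solutions and borderline solutions.

Recall the singular steady state and the Joseph–Lundgren exponent:
$$U_*=L|x|^{-m},\quad L^{p-1}=m(n-2-m),\qquad p_{JL}=1+4\frac{n-4+2\sqrt{n-1}}{(n-2)(n-10)_+}.$$

**Theorem 4.** *Let $n\ge11$ and $p\ge p_{JL}$. There exist a bounded domain $\Omega$ of class $C^\infty$ and a nonnegative $u_0\in C(\overline\Omega)$, vanishing on $\partial\Omega$, such that the solution of (1.1) is global and*
$$\|u(t)\|_\infty\ge e^{ct}\quad\text{for some $c>0$ and all large $t$.}$$
*Moreover, $u(t)$ converges in $L^2(\Omega)$ to a positive singular steady state.*

**Theorem 5.** *Let $n\ge3$, $p>p_S$ and*
$$\Omega=\bigl\{(x_1,x')\in\mathbb R\times\mathbb R^{n-1}:\ 0<|x'|<1,\ \ x_1>|x'|^{-2}+(1-|x'|)^{-1}\bigr\}.$$
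*Let $\phi\in C_c^\infty(\Omega)$ be nonnegative and nontrivial, and depend only on $x_1$ and $|x'|$. Then, for some $\lambda>0$, the solution with $u_0=\lambda\phi$ is global and unbounded.*

In the setting of Section 2.1, by contrast, borderline solutions blow up in finite time.

**Corollary 6.** *Let $\phi\in L^\infty(\Omega)$. Assume that $\Omega$ is bounded and starshaped, or that $\Omega=\mathbb R^n$ and $[\phi]_q=0$ for some $q\in(p+1,q_c)$. If $\lambda^*=\sup\{\lambda>0:T_{max}(\lambda\phi)=\infty\}$ is finite, then $T_{max}(\lambda^*\phi)<\infty$.*

Section 3 discusses sharpness and methods, and Section 4 collects known tools. The energy estimates are in Section 5, and the results on boundedness are derived from them in Section 6. Sections 7 and 8 contain the proof of Theorem 4, and Section 9 that of Theorem 5.

## 3. Discussion and ideas of proofs.

**Remarks 3.1.** (i) By [25, Section 7], a global solution as in Theorem A(ii) satisfies the hypothesis of Corollary 2(i), possibly after a time shift. The corollary also covers oscillating data, such as multiples of $(2+\sin x_1)(1+|x|)^{-m}/\log(2+|x|)$.

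(ii) Theorem 1 is false in general for $q<p+1$. Take $p=5$ and $n\ge4$. By [8], the equation in $\mathbb R^3$ has a global unbounded solution with $u_0=O(|x|^{-4})$. Viewed as a solution in $\mathbb R^n$, it has $[u_0]_q=0$ for all $1\le q<6=p+1$.

(iii) Some smallness is needed in Corollary 2(ii), since there are global unbounded solutions with $u_0=O(|x|^{-m})$; see [19, 20].

**Remarks 3.2.** The following points are not settled here.

(i) We do not treat $q=p+1$ in Theorem 1. Condition (iii) of Theorem A has the scaling of this endpoint and is not contained in our result.

(ii) For radial nonnegative data and $p>p_{JL}$, boundedness holds whenever $\ell<L$; see [17]. We do not reach this constant without symmetry.

(iii) Theorem 5 shows that convexity cannot be deleted from Theorem A(iii) for any $p>p_S$. Its domain has analytic boundary but is not uniformly regular. For smooth *bounded* domains that are not starshaped, the range $p_S<p<p_{JL}$ remains open.

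As in [25], we prove decay by showing that a critical Morrey norm of $u(t)$ becomes small, using the weighted energy of Giga and Kohn [12]. Under the hypothesis of Theorem 1 this energy need not be small initially. We therefore subtract a small global solution $v$ and estimate a modified energy of $u-v$. This costs a small power of time, which the inequality $q>p+1$ compensates. Such splittings go back to Calderón [5]. They were used to prove decay in [11] and, for $p=p_S$, in [13].

Theorem 3 combines the Pohozaev identity, already used in [6], with an almost monotonicity formula. Formulas of this kind in nonconvex domains are known [2, 16]; we give a short proof of the version we need.

For Theorem 4 we choose the steady state first and the domain afterwards. We solve the stationary equation with many point sinks and let $\Omega$ be the positivity set. This is suggested by the absorbing effect of small holes [7]. We then approach the steady state along an eigenfunction, by a shooting argument in the spirit of Herrero and Velázquez [14]. The closest earlier result is [9], on radial grow-up in a ball with the nonzero boundary value $U_*$. There the limit is approached from below. This is impossible for (1.1), where a global unbounded solution is a threshold [23].

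## 4. Preliminaries.

The letters $c,C$ denote positive constants that may change from line to line.

### 4.1. Morrey spaces.

Let $|\phi|_q=\sup_{a,R}R^{m-n/q}\|\phi\|_{L^q(B_R(a))}$ be the norm of the critical Morrey space $M^{q,2q/(p-1)}$. Hölder's inequality gives $|\phi|_2\le C|\phi|_q\le C\|\phi\|_{q_c}$ for $2\le q\le q_c$. Covering $\mathbb R^n$ by balls of radius $\sqrt t$ gives
$$\|G_t*\phi\|_\infty\le Ct^{-n/2}\sup_a\|\phi\|_{L^1(B_{\sqrt t}(a))}.\tag{4.1}$$
The next statement is a variant of [25, Proposition 6.1]. It is proved in the Appendix.

**Proposition 4.1.** *There is $\varepsilon_0(n,p)>0$ such that, if $u_0\in L^\infty(\Omega)$ and $|u_0|_2\le\varepsilon_0$, then $u$ is global and*
$$t^\beta\|u(t)\|_\infty+|u(t)|_2\le C(n,p)|u_0|_2,\qquad t>0.$$

### 4.2. Similarity variables.

Given $a\in\mathbb R^n$, $T>0$ and a function $w(x,t)$, we set
$$y=\frac{x-a}{\sqrt{T-t}},\quad s=\log\frac T{T-t},\quad W(y,s)=(T-t)^\beta w(x,t),\quad\rho=e^{-|y|^2/4},$$
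$$\psi=\int W^2\rho,\qquad X=\int|W|^{p+1}\rho,\qquad D=\int W_s^2\rho .$$
If $T=t_0+R^2$, then
$$R^{2m-n}\int_{B_R(a)}w^2(x,t_0)\,dx\le C\psi(s(t_0)).\tag{4.2}$$
Since $X\ge c\psi^{(p+1)/2}$, for every constant $B\ge0$ we have
$$\psi'\ge cX-B\ \text{ on }[s_1,\infty)\quad\Longrightarrow\quad\psi\le CB^{2/(p+1)}\ \text{ on }[s_1,\infty).\tag{4.3}$$
Otherwise $\psi$ would blow up at a finite value of $s$.

### 4.3. The linearization at $U_*$.

Here $p\ge p_{JL}$, which means that $c_*:=pL^{p-1}\le(n-2)^2/4$. Put
$$\mathcal L=\Delta+\frac{c_*}{|x|^2},\qquad\kappa_k=\Bigl(\frac{(n-2)^2}4-c_*+k(k+n-2)\Bigr)^{1/2},\qquad\gamma=\frac{n-2}2-\kappa_0 .$$
Thus $\kappa_0=0$ exactly when $p=p_{JL}$. Since $\gamma(n-2-\gamma)=c_*>m(n-2-m)$, we have $\gamma>m$.

We call the numbers $\alpha=-\frac{n-2}2\pm\kappa_k$ *roots*. The corresponding separated solutions of $\mathcal Lw=0$ are $|x|^\alpha$ times a spherical harmonic of degree $k$, together with $|x|^{-\gamma}\log|x|$ if $\kappa_0=0$. Set
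$$X_\nu=L^2(\mathbb R^n,|x|^{-2\nu-n}dx),\qquad d(\nu)=\min_k\bigl|(\nu+\tfrac{n-2}2)^2-\kappa_k^2\bigr|.$$
As $\kappa_{k+1}^2-\kappa_k^2\to\infty$, the function $d$ is unbounded on $[2,\infty)$. The following lemma is of a standard type (cf. [4]) and is also proved in the Appendix. All equations hold in $\mathbb R^n\setminus\{0\}$.

**Lemma 4.2.** *Let $d(\nu)>0$ and $|x|^2g\in X_\nu$.*

*(i) The equation $\mathcal Lw=g$ has a solution $K_\nu g$, linear in $g$, with $\|K_\nu g\|_{X_\nu}\le d(\nu)^{-1}\||x|^2g\|_{X_\nu}$.*

*(ii) If $w\in X_{\nu'}$ is a solution and $\nu'<\nu$, then $w-K_\nu g$ is a linear combination of separated solutions with roots in $(\nu',\nu)$.*

We also use the usual interior estimate. If $|\Delta w|\le C_0|x|^{-2}|w|+|g|$ in $A=\{r/2<|x|<2r\}$, then
$$|w|+r|\nabla w|\le C\bigl(r^{-n/2}\|w\|_{L^2(A)}+r^{3/2}\|g\|_{L^{2n}(A)}\bigr)\quad\text{on }|x|=r.\tag{4.4}$$

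## 5. Estimates in the Morrey space $M^{2,4/(p-1)}$.

### 5.1. The difference of two solutions in $\mathbb R^n$.

**Proposition 5.1.** *For each $\kappa>0$ there is $\eta_0(n,p,\kappa)\in(0,1)$ with the following property. Let $u,v$ be global solutions in $\mathbb R^n$ with bounded data, such that*
$$\|v(t)\|_\infty\le\varepsilon t^{-\beta}\ \ (t>0),\qquad\|G_t*(u_0-v_0)^2\|_\infty=O(t^{-m-1-\kappa})\ \ (t\to\infty).$$
*If $\eta:=\varepsilon^{\min(1,p-1)}\in(0,\eta_0]$, then*
$$\limsup_{t\to\infty}|u(t)-v(t)|_2\le C(n,p)\,\eta^{1/(p+1)}.$$

**Proof.** Constants $K$ may depend on $u,v$, but not on $a,T$. Let $w=u-v$.

**Step 1.** *The energy.* Fix $a\in\mathbb R^n$ and $T\ge2$, and let $W,V$ be the rescalings of $w,v$. Then
$$\rho W_s=\nabla\cdot(\rho\nabla W)-\beta\rho W+\rho g,\qquad g=f(V+W)-f(V).$$
Scaling and parabolic regularity give $t^{1/2}|\nabla v|+t|v_t|\le C\varepsilon t^{-\beta}$. With $h=(T-t)/t=(e^s-1)^{-1}$, it follows that
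$$|V|\le\varepsilon h^\beta,\qquad|V_s|\le C\varepsilon h^\beta(1+h+|y|^2).\tag{5.1}$$
Define
$$P(V,W)=\begin{cases}|W|^{p+1}/(p+1),&p\le2,\\ \int_0^W(f(V+\sigma)-f(V))\,d\sigma,&p>2,\end{cases}$$
so that $P\ge0$, and set
$$\mathcal E=\int\Bigl(\frac12|\nabla W|^2+\frac\beta2W^2-P\Bigr)\rho,\qquad\mathcal F=\mathcal E+\frac{h\psi}8 .$$
The equation gives
$$\mathcal E'=-D+\int\bigl((g-P_W)W_s-P_VV_s\bigr)\rho .$$

**Step 2.** *The error terms.* Let $b=\min(1,\beta)$ and $k(s)=e^{-bs}(1+h)$. We claim that
$$\mathcal E'\le-\tfrac34D+C\eta\,(kX+h^2\psi+e^{-bs}).\tag{5.2}$$
If $p\le2$, then $P_V=0$ and $|g-P_W|\le p|V|^{p-1}|W|\le p\eta h|W|$, which gives (5.2).

If $p>2$, then $g=P_W$ and $|P_V|\le C(|W|^p+|V|^{p-2}W^2)$. We use (5.1) and $h=e^{-s}(1+h)$. Where $|y|^2\le1+h$, the inequality $(1+h)^\beta|W|^p\le|W|^{p+1}+(1+h)W^2$ yields
$$|P_VV_s|\le C\eta k\bigl(|W|^{p+1}+(1+h)W^2\bigr).$$
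Where $|y|^2>1+h$, Young's inequality yields, for some $j=j(p)$,
$$|P_VV_s|\le C\eta e^{-bs}\bigl(|y|^{m+2}|W|^p+|y|^4W^2\bigr)\le C\eta e^{-bs}\bigl(|W|^{p+1}+|y|^j\bigr).$$
Integrating, and using $(1+h)^2\le2+2h^2$ and $\psi\le X+C$, we get (5.2).

**Step 3.** *A differential inequality.* Separating the cases where $|W|/|V|$ is large or bounded, we find
$$Wg-2P\ge c|W|^{p+1}-C|V|^{p-1}W^2 .$$
Hence, for small $\eta$,
$$\tfrac12\psi'=-2\mathcal E+\int(Wg-2P)\rho\ \ge\ cX-2\mathcal F.\tag{5.3}$$
Since $\frac12\psi'\le(\psi D)^{1/2}$, this implies $ckX\le2k\mathcal F+D+k^2\psi$. Moreover,
$$k^2\psi\le2h^2\psi+2e^{-bs}\psi\le2h^2\psi+\tfrac c2kX+Ce^{-bs}.$$
Therefore
$$kX\le\tfrac4ck\mathcal F+C(D+h^2\psi+e^{-bs}).\tag{5.4}$$
From $h'\le-h^2$ we also have $(h\psi)'\le-\frac12h^2\psi+2D$. Combining this with (5.2) and (5.4), we can absorb the terms in $D$ and $h^2\psi$ for small $\eta$. We obtain, with a fixed $C_1=C_1(n,p)$,
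$$\mathcal F'\le C_1\eta k\mathcal F+C\eta e^{-bs}.\tag{5.5}$$

**Step 4.** *Conclusion.* Since $u,v$ are bounded for $t\le1$, we have $|w(t)|\le KG_t*|w(0)|$ there. The Duhamel formula and $|\nabla G_t|\le Ct^{-1/2}G_{2t}$ then give
$$w^2(1)+|\nabla w(1)|^2\le KG_2*w^2(0).$$
The time $t=1$ corresponds to some $s_1\ge1/T$, with $h(s_1)=T-1$. Consequently
$$\mathcal F(s_1)\le KT^{m+1}\|G_{T+1}*w^2(0)\|_\infty\le KT^{-\kappa}.$$
Now $\int_\sigma^\infty k\le C+\log_+(1/\sigma)$. If $C_1\eta\le\frac12\min(1,\kappa)$, integrating (5.5) gives
$$\mathcal F(s)\le KT^{-\kappa/2}+C\eta\int_0^\infty e^{-b\sigma}(1+\sigma^{-1/2})\,d\sigma,\qquad s\ge s_1 .$$
Thus $\mathcal F\le C\eta$ for all $a$ and all $T\ge T_0$, where $T_0$ depends on $u,v,\eta$. By (5.3) and (4.3), $\psi\le C\eta^{2/(p+1)}$ on $[s_1,\infty)$. For $t_0\ge T_0$ we conclude by applying (4.2) with arbitrary $a$ and $R$. ∎

### 5.2. Bounded domains.

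**Proposition 5.2.** *Let $\Omega$ be bounded, let $u$ be global, and set $e(t)=\int_\Omega(|\nabla u|^2+|u|^{p+1})$. There exist $r_0,C>0$, depending only on $n,p,\Omega$, such that*
$$|u(t_1+r_0^2)|_2^{p+1}\le C\Bigl(e(t_1)+\int_{t_1}^{t_1+2r_0^2}e(t)\,dt\Bigr),\qquad t_1>0 .$$

**Proof.** Let $B$ denote the bracket on the right. Take $a\in\overline\Omega$, $0<R\le r_0\le\frac12$ and $T=t_1+r_0^2+R^2$. Let $W$ be the rescaling of $u$, and write $r=\sqrt{T-t}$ for $t\ge t_1$. Set
$$E=\int\Bigl(\frac12|\nabla W|^2+\frac\beta2W^2-\frac{|W|^{p+1}}{p+1}\Bigr)\rho,\qquad J=|\nabla W|^2+\beta W^2+|W|^{p+1},\qquad I=\int J\rho .$$
Let $\oint$ denote integration over the boundary of the rescaled domain, and $\mathbf n$ the outer normal. The identities of [12, Proposition 2.1] read
$$E'=-D-\frac14\oint(y\cdot\mathbf n)|\nabla W|^2\rho,\qquad\frac12\psi'=-2E+\frac{p-1}{p+1}X.\tag{5.6}$$
The exterior ball condition gives $(x-a)\cdot\mathbf n\ge-C|x-a|^2$ on $\partial\Omega$, that is, $y\cdot\mathbf n\ge-Cr|y|^2$.

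Extend $\mathbf n$ to a $C^1$ field on $\overline\Omega$. Multiplying the equation for $W$ by $|y|^2\,\mathbf n(a+ry)\cdot\nabla W$ and integrating by parts, we obtain
$$\oint|y|^2|\nabla W|^2\rho\le CD+C\int(1+|y|)^4J\rho .$$
We split the last integral at $|y|=r^{-1/8}$. In the outer part we have $(1+|y|)^4\rho\le Cr^{n+2}$, while $\int J\,dy\le Cr^{-n}e(t)$. Hence
$$E'\le-(1-Cr)D+Cr^{1/2}I+Cr^2e(t).$$
The second identity in (5.6) shows that $I\le\frac{4(p+1)}{p-1}E+C(ID)^{1/2}$. Hence $I\le\frac{8(p+1)}{p-1}E+CD$. For small $r_0$ we deduce, with a fixed constant $C_2$,
$$E'\le C_2r^{1/2}E+Cr^2e(t).$$
We have $\int r^{1/2}ds\le C$, $r^2ds=dt$, and $E\le Cr_0^{-n}e(t_1)$ at $t=t_1$. Thus $E\le CB$ for $t_1\le t<T$.

By (5.6), (4.3) and (4.2),
$$R^{2m-n}\int_{B_R(a)}u^2(t_1+r_0^2)\le CB^{2/(p+1)}.$$
Other centers and larger radii are handled by covering, since $\Omega$ is bounded and $2m<n$. ∎

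## 6. Proofs of Theorems 1, 3 and Corollaries 2, 6.

**Proof of Theorem 1.** Let $[u_0]_q<\varepsilon\le2\varepsilon_*$. Choose $R_0$ such that $R^{m-n/q}\|u_0\|_{L^q(B_R(a))}\le\varepsilon$ for all $a$ and all $R\ge R_0$. Put
$$v_0=u_0\mathbf 1_{\{|u_0|\le\delta\}},\qquad w_0=u_0-v_0 .$$
For small $\delta$ the same bound holds for $v_0$ at all radii, so $|v_0|_q\le\varepsilon$. By Proposition 4.1, the solution $v$ with data $v_0$ is global and $t^\beta\|v(t)\|_\infty+|v(t)|_2\le C\varepsilon$.

Since $w_0^2\le\delta^{2-q}|u_0|^q$, (4.1) gives
$$\|G_t*w_0^2\|_\infty=O(t^{-\beta q}).\tag{6.1}$$
As $m+1=\beta(p+1)$, Proposition 5.1 applies with $\kappa=\beta(q-p-1)$. Hence, for some $t_0$, the norm $|u(t_0)|_2$ is bounded by a quantity that tends to $0$ with $\varepsilon_*$. For small $\varepsilon_*$ we therefore have
$$|u(t_0)|_2<\varepsilon_0 .\tag{6.2}$$
Proposition 4.1 shows that $u$ is bounded. It also shows, after decreasing $\varepsilon_*$, that
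$$p\bigl(\|u(t)\|_\infty+\|v(t)\|_\infty\bigr)^{p-1}\le\frac\omega t\quad(t\ge2t_0),\qquad\omega:=\frac{\beta(q-2)}4 .$$
The maximum principle and (6.1) now give, for large $t$,
$$|u(t)-v(t)|\le Kt^\omega G_t*|w_0|\le Kt^{\omega-\beta q/2}=Kt^{-\beta-\omega}.$$
Thus $\limsup t^\beta\|u(t)\|_\infty\le C\varepsilon$, and we let $\varepsilon\downarrow[u_0]_q$. ∎

**Proof of Corollary 2.** Fix $q\in(p+1,q_c)$. The seminorm $[\cdot]_q$ vanishes on bounded functions with compact support, and is dominated by $|\cdot|_q\le C\|\cdot\|_{q_c}$. Also, $|x|^{-m}$ has finite $|\cdot|_q$ norm. Hence $[u_0]_q=0$ in case (i), and $[u_0]_q\le C\ell$ in case (ii). ∎

**Proof of Theorem 3.** Let $\Omega$ be starshaped with respect to $0$. The energy $\int_\Omega(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1})$ of a global solution is nonnegative [22, Theorem 17.6]. Hence $\int_1^\infty\|u_t\|_2^2\,dt<\infty$. Multiplying (1.1) by $x\cdot\nabla u+\frac n{p+1}u$ gives
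$$\Bigl(\frac{n-2}2-\frac n{p+1}\Bigr)\|\nabla u\|_2^2+\frac12\int_{\partial\Omega}(x\cdot\mathbf n)|\nabla u|^2=\int_\Omega u_t\Bigl(x\cdot\nabla u+\frac{nu}{p+1}\Bigr).$$
The first coefficient is positive, so $\|\nabla u\|_2\le C\|u_t\|_2$. Since $\int|u|^{p+1}=\|\nabla u\|_2^2+\int uu_t$, we get $e(t)\le C\|u_t\|_2^2$, and so $e\in L^1(1,\infty)$. Proposition 5.2 then gives (6.2) for some $t_0$, and Proposition 4.1 concludes the proof. ∎

**Proof of Corollary 6.** Write $u_\lambda$ for the solution with data $\lambda\phi$. If $u_{\lambda^*}$ is global, it satisfies (6.2) for some $t_0$. For $\lambda$ near $\lambda^*$, $u_\lambda$ exists on $[0,t_0]$ and
$$|u_\lambda(t_0)-u_{\lambda^*}(t_0)|\le K|\lambda-\lambda^*|\,G_{t_0}*|\phi| .$$
Since $|\phi|_2<\infty$, $u_\lambda$ also satisfies (6.2), and is therefore global. This contradicts the definition of $\lambda^*$. ∎

## 7. A bounded domain with a singular steady state.

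**Proposition 7.1.** *Let $p\ge p_{JL}$. There exist a bounded $C^\infty$ domain $\Omega\ni0$ and $U\in C^2(\overline\Omega\setminus\{0\})\cap H^1_0(\Omega)$ such that*
$$-\Delta U=U^p,\ \ U>0\ \text{ in }\Omega\setminus\{0\},\qquad U=0,\ \ \nabla U\ne0\ \text{ on }\partial\Omega,$$
*and $U=U_*+O(|x|^2)$ as $x\to0$.*

**Proof. Step 1.** *A radial solution with a spherical sink.* Let $U_0=U_*$ for $r=|x|\le1$. For $r\ge1$, let $U_0$ solve
$$U_0''+\frac{n-1}rU_0'+(U_0)_+^p=0,\qquad U_0(1)=L,\quad U_0'(1+)=A .$$
As $A\to\infty$, the function $s\mapsto A^{-2/(p+1)}U_0(1+A^{-(p-1)/(p+1)}s)$ converges locally uniformly to the solution of $V''+V_+^p=0$, $V(0)=0$, $V'(0)=1$. This solution changes sign.

We may thus fix $A>0$ such that $U_0$ has a first zero $r_1>1$. Then $U_0'(r_1)<0$ and $U_0<0$ for $r>r_1$. Let $dS$ be the surface measure of the unit sphere $S$, and let $B=A+mL$. Away from the origin,
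$$-\Delta U_0=(U_0)_+^p-B\,dS .$$

**Step 2.** *Point sinks.* Let $\{x_j\}$ be a maximal $\delta$-separated subset of $S$. Its Voronoi cells $S_j\subset S$ satisfy $S\cap B_{\delta/2}(x_j)\subset S_j\subset\overline B_\delta(x_j)$. Put $\omega_j=B|S_j|\asymp\delta^{n-1}$. With $\Gamma$ the fundamental solution of $-\Delta$, set
$$h=B\,\Gamma*dS-\sum_j\omega_j\Gamma(\cdot-x_j).$$
Given $x$, let $x_j$ be a nearest point of the net. Then $|x-x_i|\ge\delta/2$ for $i\ne j$. For $s\ge\delta$, at most $C(s/\delta)^{n-1}$ of the points lie in $B_s(x)$. Hence
$$\sum_{i\ne j}\omega_i|x-x_i|^{1-n}\le C|\log\delta|.\tag{7.1}$$
A cell with $|x-x_i|\ge2\delta$ contributes at most $C\delta\omega_i|x-x_i|^{1-n}$ to $|h(x)|$. The number of other cells is bounded. Moreover $\int_{S_i}\Gamma(x-\cdot)\,dS\le C\delta$ for all $i$, and $\omega_i\Gamma(x-x_i)\le C\delta$ for $i\ne j$. Therefore
$$|h(x)+\omega_j\Gamma(x-x_j)|\le C\delta|\log\delta|.\tag{7.2}$$
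In particular, as $\delta\to0$, we have $h\le o(1)$ everywhere. Also $h\to0$ locally uniformly off $S$, together with its derivatives.

**Step 3.** *Correction.* Let $R=r_1+1$, and choose $M$ with $U_0+1\le M|x|^{-m}$ in $B_R$. Set
$$f_x(s)=\mathbf 1_{B_R}(x)\min(s_+,M|x|^{-m})^p .$$
This function is Lipschitz in $s$, with constant $pM^{p-1}|x|^{-2}$. Take a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ in $B_{1/4}$ and $\chi=1$ outside $B_{1/2}$. Consider, in $\mathbb R^n\setminus\{0\}$,
$$-\Delta w=\mathcal R(w):=f_x(U_0+\chi h+w)-f_x(U_0)+2\nabla\chi\cdot\nabla h+h\Delta\chi.\tag{7.3}$$
Fix $\nu\ge2$ with $d(\nu)\ge2(c_*+pM^{p-1})$. By Lemma 4.2(i), the map
$$w\mapsto K_\nu\bigl(c_*|x|^{-2}w-\mathcal R(w)\bigr)$$
is a contraction of $X_\nu$ with constant $\frac12$. Its fixed point solves (7.3).

The function $\mathcal R(0)$ is supported in $\{\frac14\le|x|\le R\}$, is bounded uniformly in $\delta$, and tends to $0$ a.e. So it tends to $0$ in $L^{2n}$, and $\|w\|_{X_\nu}\to0$. By (4.4),
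$$|w|+|x||\nabla w|\le o(1)|x|^\nu\quad\text{in }B_R.\tag{7.4}$$
Set $U=U_0+\chi h+w$. For small $\delta$ we have $U\le U_0+1$, so the upper truncation in $f_x$ is inactive. Thus $-\Delta U=U_+^p$ in $B_R$, away from $0$ and the points $x_j$.

**Step 4.** *The positivity set.* Fix a thin shell $\Sigma$ around $S$ in which $\chi=1$ and $L/2\le U_0\le2L$. In $B_R\setminus\Sigma$ we have $U-U_0\to0$ in $C^1$. So the zero set of $U$ there is a radial graph close to $\{|x|=r_1\}$, on which $\nabla U\ne0$.

Let $x\in\Sigma$, with nearest point $x_j$, and write $U=\tilde U_j-\omega_j\Gamma(\cdot-x_j)$. The function $U_0+B\,\Gamma*dS$ is $C^1$ across $S$ and independent of $\delta$. So (7.1), (7.2) and (7.4) give
$$L/4\le\tilde U_j(x)\le3L,\qquad|\nabla\tilde U_j(x)|\le C|\log\delta| .$$
Put $\delta_1=\delta^{(n-1)/(n-2)}=o(\delta)$, so that $\omega_j\Gamma(x-x_j)\asymp(\delta_1/|x-x_j|)^{n-2}$. For a suitable constant $C_0$, we have $U(x)>0$ if $|x-x_j|\ge C_0\delta_1$. For $0<|x-x_j|\le C_0\delta_1$, the derivative of $U$ along rays from $x_j$ is at least $c/\delta_1-C|\log\delta|>0$. Finally, $U\to-\infty$ at $x_j$.

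Fix $\delta$ small. It follows that $\Omega=\{x\in B_R:U>0\}\cup\{0\}$ is a perturbed ball from which finitely many disjoint closed starshaped holes have been removed. It is connected, and $\nabla U\ne0$ on $\partial\Omega$. The behavior of $U$ at $0$, and the fact that $U\in H_0^1(\Omega)$, follow from (7.4) and $2m+2<n$.

By Schauder theory, $U$ is $C^3$ near $\partial\Omega$, so $\partial\Omega$ is $C^3$. To get more, choose local coordinates with $\partial_nU\neq0$ and define $\Psi$ by $U(y',\Psi(y))=y_n$. Then $\Psi$ solves an elliptic equation $a_{ij}(\nabla\Psi)\partial_{ij}\Psi=(y_n)_+^p$ with smooth $a_{ij}$. The right side does not depend on $y'$. Difference quotients and Schauder estimates therefore give derivatives of all orders in $y'$. Hence $\partial\Omega$, which is locally the graph of $\Psi(\cdot,0)$, is $C^\infty$. ∎

## 8. Proof of Theorem 4.

Let $\Omega$ and $U$ be given by Proposition 7.1, and write $r=|x|$. Then $pU^{p-1}=c_*r^{-2}+b(x)$, where $b$ is bounded, and smooth in $\Omega\setminus\{0\}$.

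For $\psi=r^{-(n-2)/2}y(\log r,x/r)\in C_c^\infty(\Omega\setminus\{0\})$ we have
$$\|\psi\|_{\mathcal H}^2:=\int\Bigl(|\nabla\psi|^2-\frac{c_*}{r^2}\psi^2\Bigr)=\int_{\mathbb R\times S}\bigl(y_s^2+|\nabla_Sy|^2+\kappa_0^2y^2\bigr).$$
Let $\mathcal H\supset H_0^1(\Omega)$ be the completion for this norm. Since $y$ vanishes for large $s$,
$$\|\psi(r\,\cdot)\|_{L^2(S)}\le Cr^{-(n-2)/2}|\log r|^{1/2}\|\psi\|_{\mathcal H},\qquad r\le\tfrac12 .\tag{8.1}$$
The norm also controls the $H^1$ norm away from $0$, so $\mathcal H$ embeds compactly in $L^2(\Omega)$. The form $Q(\psi)=\|\psi\|_{\mathcal H}^2-\int b\psi^2$ thus defines a selfadjoint operator $H=-\Delta-pU^{p-1}$ with compact resolvent and a positive first eigenfunction $\varphi_1$.

**Lemma 8.1.** *Every eigenfunction of $H$ is $O(r^{-\gamma})$. There is an eigenvalue $\mu>0$, other than the first, whose eigenspace is an orthogonal sum $\mathbb R\varphi\oplus F_0$ with the following properties: $r^\gamma\varphi\to1$ as $x\to0$, and the elements of $F_0$ are $O(r^{\delta-\gamma})$ for some $\delta>0$.*

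**Proof.** Let $\chi\in C_c^\infty(\Omega)$ equal $1$ near $0$. Choose $\nu_0<-\frac{n-2}2$ and $\delta\in(0,1)$ such that $-\gamma$ is the only root in $[\nu_0,\delta-\gamma]$. By (8.1), $\chi\psi\in X_{\nu_0}$ for all $\psi\in\mathcal H$.

If $\psi\in D(H)$ and $\chi\psi,\chi H\psi\in X_\nu$, then $r^2\mathcal L(\chi\psi)\in X_{\nu'}$ for all $\nu'\le\nu+2$. We apply Lemma 4.2(ii) repeatedly. For a large integer $J$ and all $\psi\in D(H^J)$, we obtain
$$\chi\psi-\ell(\psi)r^{-\gamma}\in X_{\delta-\gamma},$$
where $\ell$ is a continuous linear form on $D(H^J)$. When $\kappa_0=0$, a term in $r^{-\gamma}\log r$ is excluded by (8.1). For an eigenfunction, (4.4) then gives
$$\psi=\ell(\psi)r^{-\gamma}+O(r^{\delta-\gamma}).$$

We claim that $\ell(\varphi_1)\neq0$. Let $g(r)>0$ be the spherical mean of $r^\gamma\varphi_1$, and let $j=n-1-2\gamma\ge1$. Near $0$ we have $|(r^jg')'|\le Cr^jg$. So $r^jg'$ has a limit at $0$, and this limit vanishes because $g$ is bounded. Hence $|g(r)-\ell(\varphi_1)|\le Cr^2\sup_{(0,r)}g$. If $\ell(\varphi_1)=0$, this forces $g=0$ near $0$, a contradiction.

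Suppose that $\ell$ vanishes on all but finitely many eigenspaces. Eigenfunction expansions converge in $D(H^J)$, so $\ell=\langle\cdot,\Phi\rangle$ for some nonzero $\Phi\in L^2$. But $\ell$ vanishes on $C_c^\infty(\Omega\setminus\{0\})$, which is contained in $D(H^J)$ and dense in $L^2$. This is impossible.

So $\ell$ is nonzero on eigenspaces with arbitrarily large eigenvalue. We choose one of them, let $F_0$ be the kernel of $\ell$ in it, and take $\varphi\perp F_0$ with $\ell(\varphi)=1$. ∎

Let $F_-$ and $F_+$ be the spectral subspaces for the eigenvalues below and above $\mu$. Denote by $\Pi_-,\Pi_0,\Pi_+$ the orthogonal projections onto $F_-,F_0,F_+$. The space $F=F_-\oplus F_0$ has finite positive dimension.

Fix $r_0\le\frac14$ such that $\overline B_{r_0}\subset\Omega$, $r_0^{-1}\ge2\mu+1+\|b\|_\infty$, and
$$\tfrac12\le r^\gamma\varphi\le2,\quad\varphi\ge2\qquad\text{for }0<r\le r_0 .$$
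We shall choose a large $M$, then a small $\eta$, then a small $\varepsilon$. The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly in time and in the parameter $\xi$ below.

**Step 1.** *Initial data.* Let $\sigma=\gamma-m>0$. For small $a>0$, define a length $\lambda=\lambda(a)$ and a function $Y$ by
$$\begin{aligned}a&=\lambda^\sigma,&Y&=1&&\text{if }p>p_{JL},\\ a&=\lambda^\sigma|\log\lambda|,&Y&=\frac{\log(r/\lambda)}{|\log\lambda|}&&\text{if }p=p_{JL}.\end{aligned}$$
In both cases $\mathcal L(r^{-\gamma}Y)=0$, $\lambda^\sigma\le a$, and $aY=\lambda^\sigma$ at $r=e\lambda$. Also $2r\le Y\le1$ for $e\lambda\le r\le r_0$. Our barrier is
$$Z=Ma\,r^{-\gamma}(Y-r),\qquad e\lambda\le r\le r_0 .$$

Let $\lambda_0,Y_0$ correspond to $a=\varepsilon$, and put $\chi_0=\min(1,(r/\lambda_0-1)_+)$. For $\xi$ in the ball $\mathcal B=\{\xi\in F:\|\xi\|_2\le2\eta\varepsilon\}$, we take
$$u_0=\chi_0\bigl(U-(\varepsilon\varphi+\xi)Y_0\bigr)_+ .$$
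This function is nonnegative and continuous. It vanishes on $\partial\Omega$ and near $0$, and it depends continuously on $\xi$ in the uniform norm. We decompose the solution as
$$z:=U-u=a(t)\varphi+\zeta,\qquad\zeta\perp\varphi .$$
From now on $\lambda,Y,Z$ are evaluated at $a=a(t)$. We have
$$z_t+Hz=-N,\qquad N=u^p-U^p-pU^{p-1}(u-U)\ge0.\tag{8.2}$$
On compact subintervals of $[0,T_{max})$ we have $N=O(r^{-m-2})$. By (8.1), $N$ is then continuous with values in $\mathcal H'$. In particular, $a$, $\Pi_-\zeta$ and $\Pi_0\zeta$ are $C^1$ in time.

For small $\eta$ we have $|\xi|\le\varepsilon\varphi/2$ in $\overline B_{r_0}$, so $z(0)>0$ there. Also $|z(0)|\le C\varepsilon r^{-\gamma}$ in $\Omega$. Eigenfunctions are $O(U)$ near $\partial\Omega$, so $z(0)=\varepsilon\varphi+\xi+o(\varepsilon)$ uniformly outside any neighborhood of $0$. Consequently,
$$a(0)=\varepsilon(1+o(1)),\qquad\zeta(0)=\xi+o(\varepsilon)\ \text{ in }L^2(\Omega)\text{ and in }L^\infty(\Omega\setminus B_{r_0/2}).\tag{8.3}$$
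In particular $\lambda(a(0))/\lambda_0\to1$. So at $t=0$, for $e\lambda\le r\le r_0$, we have $\chi_0=1$ and $Y_0\le2Y$. Hence $z(0)\le Z(0)$ if $M\ge16$.

**Step 2.** *Bounds near the singularity.* In Steps 2–4 we assume that, on some interval $[0,t_1]$ with $t_1<T_{max}$,
$$a>0,\qquad|a'/a+\mu|\le\mu/2,\qquad|\zeta|\le a\ \text{ in }\Omega\setminus B_{r_0}.\tag{8.4}$$
Then $\frac\varepsilon2e^{-2\mu t}\le a\le2\varepsilon e^{-\mu t/2}$, and $a\le z\le3ar_0^{-\gamma}$ on $\partial B_{r_0}$.

As in [3], consider $\Phi_k(s)=(s^{1-p}+k)^{-\beta}$ for $k>0$. This function is bounded and concave, and $s^p\Phi_k'=\Phi_k^p$. So $\Phi_k(U)$ is a bounded stationary supersolution in $B_{r_0}\setminus\{0\}$, and hence a weak supersolution in $B_{r_0}$. For small $k$ it lies above $u$ on the parabolic boundary. Thus
$$u\le\Phi_k(U)\le\min(U,k^{-\beta})\quad\text{in }B_{r_0}\times[0,t_1],\tag{8.5}$$
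where $k$ depends only on $u_0$ and an upper bound for $t_1$. So $u$ cannot blow up while (8.4) holds.

Next, $\mathcal Lr^{1-\gamma}=(2\kappa_0+1)r^{-1-\gamma}$, and $|Y_t|\le1$ for $e\lambda\le r\le r_0$ if $\varepsilon$ is small. Therefore
$$Z_t+HZ\ge Ma\,r^{-\gamma}\bigl(r^{-1}-2\mu-1-\|b\|_\infty\bigr)\ge0 .$$
For large $M$ we have $Z\ge U\ge z$ at $r=e\lambda$, and $Z\ge z$ at $r=r_0$. By (8.2) and the maximum principle,
$$z\le Z\le M\lambda^\sigma r^{-\gamma}\log(r/\lambda),\qquad e\lambda\le r\le r_0.\tag{8.6}$$

**Step 3.** *The nonlinear term.* In $B_{r_0}$ we have $0\le z\le U$, so $N\le CU^{p-2}z^2\le Cr^{m-2}z^2$. Together with (8.6), this gives
$$N\le C\lambda^\sigma r^{-\gamma-2}\min\bigl((r/\lambda)^\sigma,(r/\lambda)^{-\sigma/2}\bigr).$$
If $\|\psi(r\,\cdot)\|_{L^2(S)}\le r^{-(n-2)/2}\omega(r)$, it follows that
$$\int_{B_{r_0}}N|\psi|\le C\lambda^\sigma\int_0^{r_0}r^{\kappa_0}\omega(r)\min\bigl((r/\lambda)^\sigma,(r/\lambda)^{-\sigma/2}\bigr)\frac{dr}r.\tag{8.7}$$
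For $\|\psi\|_{\mathcal H}\le1$ we may take $\omega=C|\log r|^{1/2}$. If $\kappa_0>0$, the right side of (8.7) is then $o(\lambda^\sigma)$. If $\kappa_0=0$, it is $O(\lambda^\sigma|\log\lambda|^{1/2})$. In both cases it is $o(a)$.

For normalized $\psi\in F_0$ we may take $\omega=Cr^\delta$, and we may assume $\delta<\sigma/2$. The right side is then $O(a^{1+\delta/\sigma})$.

Outside $B_{r_0/2}$ we have $|z|\le Ca$, so $N\le Ca^{\min(p,2)}$. Fixing $0<\theta<\min(1,p-1,\delta/\sigma)$, we conclude that
$$\|N\|_{\mathcal H'}=o(1)\,a,\qquad\|\Pi_0N\|_2=o(1)\,a^{1+\theta}.\tag{8.8}$$
Testing (8.2) with $\varphi$ gives
$$a'/a=-\mu+o(1).\tag{8.9}$$
The pointwise bounds used in this step hold at $t=0$ for every $\xi\in\mathcal B$, by Step 1. So (8.8) and (8.9) hold at $t=0$. For small $\eta$, (8.4) therefore holds strictly at $t=0$.

**Step 4.** *The remainder.* Put
$$\Xi=\frac{\Pi_-\zeta}{\eta a}+\frac{\Pi_0\zeta}{a^{1+\theta}}\in F,$$
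and assume in addition that $\|\Xi\|_2\le1$ on $[0,t_1]$.

There is $\mu'>\mu$ such that $Q(\psi)\ge\mu'\|\psi\|_2^2+c\|\psi\|_{\mathcal H}^2$ on $F_+$. Testing (8.2) with $\Pi_+\zeta$ and using (8.8), we get
$$\frac d{dt}\|\Pi_+\zeta\|_2^2+2\mu'\|\Pi_+\zeta\|_2^2\le o(1)\,a^2 .$$
By (8.3) and (8.9), this implies $\|\Pi_+\zeta\|_2=o(1)a$. Hence $\|\zeta\|_2\le2\eta a$.

In $\Omega\setminus B_{r_0/2}$, the equation
$$\zeta_t+H\zeta=-N-(a'+\mu a)\varphi$$
has a bounded potential, and its right side is $o(1)a$ in the uniform norm. Moreover $\zeta=0$ on $\partial\Omega$, and $|\zeta(0)|\le C\eta\varepsilon$ in this region. The function $a$ varies by a bounded factor on unit time intervals. The local $L^2$–$L^\infty$ estimate gives
$$|\zeta|\le C_3\eta a\quad\text{in }\Omega\setminus B_{r_0},$$
with $C_3$ independent of $\eta,\varepsilon,t_1$. We fix $\eta\le1/(2C_3)$. Then all the inequalities in (8.4) are strict on $[0,t_1]$.

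Finally, let $\mu_-$ be the largest eigenvalue below $\mu$. Projecting (8.2) onto $F$ and using (8.8) and (8.9), we find
$$\tfrac12\tfrac d{dt}\|\Xi\|_2^2\ge\min(\mu-\mu_-,\theta\mu)-o(1)>0\qquad\text{whenever }\|\Xi\|_2=1.\tag{8.10}$$

**Step 5.** *Choice of $\xi$.* Set $\tau(\xi)=0$ if $\|\Xi(0)\|_2\ge1$. Otherwise, let $\tau(\xi)$ be the supremum of the $t_1<T_{max}$ such that (8.4) and $\|\Xi\|_2<1$ hold on $[0,t_1]$. If $0<\tau<\infty$, then $\tau<T_{max}$ by Step 2, and $\|\Xi(\tau)\|_2=1$ by Step 4.

Suppose that $\tau$ is finite on all of $\mathcal B$. By Step 4, (8.10) and continuous dependence, $\tau$ is continuous. So $\xi\mapsto\Xi(\tau(\xi))$ maps $\mathcal B$ continuously into $F\setminus\{0\}$.

On $\partial\mathcal B$, (8.3) gives $\Xi(0)=\mathcal D(\xi+o(\varepsilon))$, where $\mathcal D$ is symmetric and $\mathcal D\ge(\eta a(0))^{-1}$. Hence $\|\Xi(0)\|_2>1$ and $\tau=0$ there. Deforming $\mathcal D$ to the identity and then removing the term $o(\varepsilon)$, we see that the restriction of the map to $\partial\mathcal B$ is homotopic in $F\setminus\{0\}$ to the inclusion. This contradicts Brouwer's theorem.

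So $\tau(\xi)=\infty$ for some $\xi$. The corresponding solution is global, and
$$\|u(t)-U\|_2\le Ca(t)\le Ce^{-\mu t/2}.$$
By (8.6), for a large fixed $K$ and all large $t$, we have $z\le U/2$ at $r=K\lambda$. Therefore
$$\|u(t)\|_\infty\ge c\lambda^{-m}\ge c\,a^{-m/\sigma}\ge c\,e^{\mu mt/(2\sigma)} .$$
This proves Theorem 4. ∎

## 9. Proof of Theorem 5.

We use the following Liouville theorems [21, 18]. For every $p>1$, the equation $v_t-\Delta v=v^p$ has no nontrivial bounded nonnegative solution on $\mathbb R^2\times\mathbb R$. Nor does it have one on $\mathbb R^2_+\times\mathbb R$ with zero boundary values.

Let $u_\lambda$ be the solution with data $\lambda\phi$. Small multiples of $e^{-t/2}\cos x_2$ are supersolutions in $\Omega$, so $0$ is asymptotically stable in $L^\infty$. For large $\lambda$, $u_\lambda$ blows up. Hence the set of $\lambda\ge0$ for which $u_\lambda$ is global and tends uniformly to $0$ is an interval $[0,\bar\lambda)$ with $0<\bar\lambda<\infty$. We show that $u=u_{\bar\lambda}$ is global and unbounded.

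**Step 1.** We claim that the finite numbers $S_\lambda=\sup_{x,t}|x'|\,u_\lambda^{1/m}$ are bounded for $\lambda<\bar\lambda$.

Otherwise, take $\lambda_k$ with $S_{\lambda_k}\to\infty$, and points $(x_k,t_k)$ at which at least half of the supremum is attained. Put $\ell_k=u_{\lambda_k}(x_k,t_k)^{-1/m}$. Then $\ell_k/|x_k'|\to0$, and $t_k\ge c>0$ by the local theory.

Regard $u_{\lambda_k}$ as a function of $(x_1,|x'|,t)$, and rescale it parabolically by $\ell_k$ around the chosen point. The rescaled functions equal $1$ at the origin and are bounded by $4^m$ where $|x'|\ge|x_k'|/2$. There the drift coefficient $(n-2)\ell_k/|x'|$ tends to $0$.

The planar section of $\Omega$ in the variables $(x_1,|x'|)$ is convex and uniformly smooth. So, along a subsequence, the rescaled domains converge to a plane or a half-plane. Parabolic estimates produce a limit which contradicts the Liouville theorems.

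**Step 2.** *$u$ is global.* By Step 1, $u_\lambda^{p-1}\le K|x'|^{-2}\le Kx_1$ in $\Omega$, with $K$ independent of $\lambda<\bar\lambda$. Given $T>0$, the function
$$Z=C_T\exp\bigl(K^2T^2t-K(T-t)x_1\bigr)$$
is bounded and satisfies $Z_t-\Delta Z\ge Kx_1Z$ in $\Omega\times[0,T]$. Choose $C_T$ such that $Z(0)\ge\bar\lambda\phi$. Then $u_\lambda\le Z$ for all $\lambda<\bar\lambda$. By continuous dependence, $u$ exists on $[0,T]$.

**Step 3.** *$u$ is unbounded.* Suppose that $u$ is bounded. Its energy $E(t)$ is nonincreasing and nonnegative, so $\|u_t(t_k)\|_2\to0$ for some $t_k\to\infty$. The identity
$$\frac{p-1}2\|\nabla u\|_2^2=(p+1)E+\int_\Omega uu_t$$
and the Poincaré inequality show that $u(t_k)$ is bounded in $H_0^1(\Omega)$.

Since $u$ does not decay, we have $c\le\|u(t_k+1)\|_\infty\le C\|G_1*u(t_k)\|_\infty$. By (4.1), there are $a_k\ge0$ such that a subsequence of $u(\cdot+a_ke_1,t_k)$ converges weakly in $H^1(\mathbb R^n)$ to a bounded function $w\ge0$ with $w\not\equiv0$. We may assume that either $a_k=0$ for all $k$, or $a_k\to\infty$. Let $\chi\in C_c^\infty(\mathbb R)$ be nonnegative and equal to $1$ near $0$.

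In the first case, $w\in H_0^1(\Omega)$ is a steady state. As in [10], we multiply its equation by $\chi(x_1/R)\partial_1w$ and let $R\to\infty$. This gives $\int_{\partial\Omega}\mathbf n_1|\nabla w|^2=0$. Since $\mathbf n_1<0$ everywhere, Hopf's lemma is contradicted.

In the second case, $w\in H_0^1(\mathcal C)$, where $\mathcal C=\{|x'|<1\}$, and $-\Delta w=w^p$ off the axis. The axis has zero capacity because $n\ge3$, so the equation holds in all of $\mathcal C$. Multiplying it by $\chi(x_1/R)(x\cdot\nabla w+\frac n{p+1}w)$ and letting $R\to\infty$, we get
$$\Bigl(\frac{n-2}2-\frac n{p+1}\Bigr)\int_{\mathcal C}|\nabla w|^2\le0 .$$
Hence $w=0$, again a contradiction. ∎

## Appendix.

**Proof of Proposition 4.1.** We use a supersolution of the type found in [24, 15]. Let $\alpha=\min(2,p)$ and $Z=G_t*|u_0|^\alpha$. By Jensen's inequality and (4.1),
$$G_t*|u_0|\le Z^{1/\alpha}\le(G_t*u_0^2)^{1/2}\le C|u_0|_2\,t^{-\beta}.$$
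Put $\bar u=2Z^{1/\alpha}$. Since $1-\beta(p-\alpha)=\beta(\alpha-1)>0$, we have
$$\int_0^tG_{t-s}*\bar u^p(s)\,ds\le2^pZ(t)\int_0^t\|Z(s)\|_\infty^{(p-\alpha)/\alpha}ds\le C|u_0|_2^{p-1}Z^{1/\alpha}(t).$$
The Dirichlet heat kernel is dominated by $G_t$. So, for small $\varepsilon_0$, all Picard iterates for (1.1) are bounded in modulus by $\bar u\le2\|u_0\|_\infty$. Hence $u$ is global and $|u|\le2(G_t*u_0^2)^{1/2}$. Both estimates follow, the Morrey bound by Fubini's theorem. ∎

**Proof of Lemma 4.2.** Write $w=r^\nu y(\log r,x/r)$ and $\tilde\nu=\nu+\frac{n-2}2$. This identifies $X_\nu$ with $L^2(\mathbb R\times S)$. On spherical harmonics of degree $k$, the operator $r^2\mathcal L$ becomes $(\partial_s+\tilde\nu)^2-\kappa_k^2$. Its Fourier symbol satisfies
$$|(i\tau+\tilde\nu)^2-\kappa_k^2|\ge|\tilde\nu^2-\kappa_k^2|\ge d(\nu),$$
which proves (i).

In (ii), each spherical harmonic component of $w-K_\nu g$ is a combination of separated solutions. It lies in $X_{\nu'}$ near $0$ and in $X_\nu$ near infinity. So only roots in $(\nu',\nu)$ can occur. ∎

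## REFERENCES

[1] S. Blatt and M. Struwe, An analytic framework for the supercritical Lane–Emden equation and its gradient flow, *Int. Math. Res. Notices* (2015), 2342–2385.

[2] S. Blatt and M. Struwe, Boundary regularity for the supercritical Lane–Emden heat flow, *Calc. Var. Partial Differential Equations* 54 (2015), 2269–2284.

[3] H. Brezis, T. Cazenave, Y. Martel and A. Ramiandrisoa, Blow up for $u_t-\Delta u=g(u)$ revisited, *Adv. Differential Equations* 1 (1996), 73–90.

[4] L. Caffarelli, R. Hardt and L. Simon, Minimal surfaces with isolated singularities, *Manuscripta Math.* 48 (1984), 1–18.

[5] C.P. Calderón, Existence of weak solutions for the Navier–Stokes equations with initial data in $L^p$, *Trans. Amer. Math. Soc.* 318 (1990), 179–200.

[6] K.-S. Chou, S.-Z. Du and G.-F. Zheng, On partial regularity of the borderline solution of semilinear parabolic problems, *Calc. Var. Partial Differential Equations* 30 (2007), 251–275.

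[7] D. Cioranescu and F. Murat, Un terme étrange venu d'ailleurs, in *Collège de France Seminar*, Vol. II, Pitman, 1982.

[8] M. del Pino, M. Musso and J. Wei, Infinite-time blow-up for the 3-dimensional energy-critical heat equation, *Anal. PDE* 13 (2020), 215–274.

[9] J.W. Dold, V.A. Galaktionov, A.A. Lacey and J.L. Vázquez, Rate of approach to a singular steady state in quasilinear reaction-diffusion equations, *Ann. Scuola Norm. Sup. Pisa* 26 (1998), 663–687.

[10] M.J. Esteban and P.-L. Lions, Existence and non-existence results for semilinear elliptic problems in unbounded domains, *Proc. Roy. Soc. Edinburgh A* 93 (1982), 1–14.

[11] I. Gallagher, D. Iftimie and F. Planchon, Asymptotics and stability for global solutions to the Navier–Stokes equations, *Ann. Inst. Fourier* 53 (2003), 1387–1424.

[12] Y. Giga and R.V. Kohn, Characterizing blowup using similarity variables, *Indiana Univ. Math. J.* 36 (1987), 1–40.

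[13] S. Gustafson and D. Roxanas, Global, decaying solutions of a focusing energy-critical heat equation in $\mathbb R^4$, arXiv:1707.07644.

[14] M.A. Herrero and J.J.L. Velázquez, Explosion de solutions d'équations paraboliques semilinéaires supercritiques, *C. R. Acad. Sci. Paris Sér. I* 319 (1994), 141–145.

[15] K. Hisa and K. Ishige, Existence of solutions for a fractional semilinear parabolic equation with singular initial data, *Nonlinear Anal.* 175 (2018), 108–132.

[16] H. Miura, J. Takahashi and E. Zhanpeisov, Blow-up rate for the subcritical semilinear heat equation in non-convex domains, arXiv:2510.17229.

[17] N. Mizoguchi, Boundedness of global solutions for a supercritical semilinear heat equation and its application, *Indiana Univ. Math. J.* 54 (2005), 1047–1059.

[18] P. Poláčik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: parabolic equations, *Indiana Univ. Math. J.* 56 (2007), 879–908.

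[19] P. Poláčik and E. Yanagida, On bounded and unbounded global solutions of a supercritical semilinear heat equation, *Math. Ann.* 327 (2003), 745–771.

[20] P. Poláčik and E. Yanagida, Global unbounded solutions of the Fujita equation in the intermediate range, *Math. Ann.* 360 (2014), 255–266.

[21] P. Quittner, Liouville theorems for scaling invariant superlinear parabolic problems with gradient structure, *Math. Ann.* 364 (2016), 269–292.

[22] P. Quittner and Ph. Souplet, *Superlinear parabolic problems. Blow-up, global existence and steady states*, 2nd ed., Birkhäuser, 2019.

[23] P. Quittner and Ph. Souplet, Threshold, subthreshold and global unbounded solutions of superlinear heat equations, arXiv:2504.11813.

[24] J.C. Robinson and M. Sierżęga, Supersolutions for a class of semilinear heat equations, *Rev. Mat. Complut.* 26 (2013), 341–360.

[25] Ph. Souplet, Morrey spaces and classification of global solutions for a supercritical semilinear heat equation in $\mathbb R^n$, *J. Funct. Anal.* 272 (2017), 2005–2037; arXiv:1604.01667.
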